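# The sharp size of a localized gravitational field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which convex sets Ω ⊂ ℝⁿ can carry nontrivial finite-energy initial data for the Einstein equations that are exactly Minkowskian outside Ω. The answer is an integral test involving the volume and inradius of Ω. It shows that the exponent 3/(n+1) in the construction of Mao and Tao is the true threshold and is not attained. In dimension three, for regions of revolution, the threshold holds with no asymptotic hypothesis. For example, a complete three-manifold of nonnegative scalar curvature containing the Euclidean exterior of {|x′| ≤ x₃^{3/4}} is ℝ³. This fails for every larger exponent.

## 1. Introduction

Let n ≥ 3. For initial data (g,k), set
$$2\mu=R_g+(\operatorname{tr}k)^2-|k|^2,\qquad J=\operatorname{div}(k-(\operatorname{tr}k)g).$$
The data are *vacuum* if μ = J = 0. They satisfy the *dominant energy condition* if μ ≥ |J|. Data on ℝⁿ are *localized in* Ω if (g,k) = (δ,0) outside Ω. They are *trivial* if they are induced on a spacelike hypersurface of Minkowski space. All data in this paper are smooth.

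In which sets can nontrivial data be localized? Versions of this question were posed by Carlotto–Schoen [CS], Carlotto [Ca, Open Problem 3.14] and Mao–Tao [MT, Question 1].

### Previous results

The positive mass theorem [SY, Wi] excludes bounded sets. Carlotto and Schoen [CS] localized vacuum data in arbitrarily narrow cones. The optimal decay rate in cones was obtained in [ACR, MT, LL]. Mao and Tao [MT] went below cones, constructing vacuum data in
$$\{|x'|\le x_n^\alpha\},\qquad \tfrac{3}{n+1}<\alpha<1 .$$
They left the range 0 < α ≤ 3/(n+1) open.

To my knowledge, the known obstructions for such regions assume decay of the metric inside the region. At the Schwarzschild decay rate, the curved region must subtend a positive solid angle [CS, §2.2]. Recent rigidity theorems [MY, YZ, CLW] dispense with decay of derivatives, but assume |g−δ| = o(|x|^{2−n}) or more. Rigidity for arbitrary compact fill-ins of bounded convex sets is due to Miao [Mi] and Shi–Tam [ST].

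### New results

Say that data on ℝⁿ have *finite energy* if
$$C^{-1}\delta\le g\le C\delta,\qquad \int_{\mathbb R^n}|\partial g|^2+|k|^2<\infty .$$
This includes all asymptotically flat data on ℝⁿ with decay rate greater than (n−2)/2. It imposes no pointwise decay.

For a nonempty open convex set Ω, let V(r) and w(r) be the volume and inradius of Ω ∩ B_r. Define
$$I(\Omega)=\int^\infty\frac{r^3}{V(r)\,w(r)^2}\,dr .$$
Convergence is unaffected by translating or dilating Ω.

**Theorem 1 (the criterion).** *For a nonempty open convex Ω ⊂ ℝⁿ, the following are equivalent.*

(a) *I(Ω) < ∞.*

(b) *There is a nonflat scalar-flat metric of finite energy on ℝⁿ, localized in Ω, such that g−δ and all its derivatives tend to zero at infinity.*

(c) *There are nontrivial finite-energy data (g,k) on ℝⁿ that satisfy the dominant energy condition and are localized in Ω.*

Here are some instances.

| Region | Localization is possible exactly when |
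|---|---|
| $\lvert x'\rvert<x_n^\alpha$, with $0\le\alpha\le1$ | $\alpha>3/(n+1)$ |
| $\lvert x'\rvert<a(x_n)$, with $a>0$ concave on $(0,\infty)$ | $\int^\infty t^2a(t)^{-n-1}dt<\infty$ |
| $\lvert x_i\rvert<x_n^{\alpha_i}$ for $i<n$, with $0\le\alpha_i\le1$ | $\sum\alpha_i+2\min\alpha_i>3$ |
| $B^{n-m}\times\mathbb R^m$, with $m<n$ | $m\ge5$ |

In particular, for n ≥ 6 a nontrivial vacuum field fits between two parallel hyperplanes. Such a field necessarily falls outside the decay class of [CS, §2.2].

The construction also shields large data, such as black holes.

**Theorem 2 (shielding).** *Let Ω be open and convex, with 0 ∈ Ω and I(Ω) < ∞. Let (M,g₀) be scalar-flat, with an end ℝⁿ∖B on which*
$$|g_0-\delta|+|x||\partial g_0|+|x|^2|\partial^2g_0|\to0 .$$
*Given L, for all large λ there is a scalar-flat metric g on M that differs from g₀ only in the part |x| > L of this end, and equals δ on this end outside λΩ. On the end, ∂g ∈ L² near infinity, and g−δ tends to zero with all derivatives.*

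The last theorem removes all asymptotic hypotheses in the physical dimension.

**Theorem 3 (unconditional rigidity).** *Let a : (0,∞) → (0,∞) be concave, and let Ω_a = {x₃ > 0, |x′| < a(x₃)} ⊂ ℝ³. Suppose that*
$$\int_1^\infty\frac{t^2}{a(t)^4}\,dt=\infty .\tag{1.1}$$
*Let (M,g) be a complete connected three-manifold without boundary, with R ≥ 0. If an open subset of M is isometric to $\mathbb R^3\setminus\overline{\Omega}_a$, then M is isometric to ℝ³.*

Nothing is assumed about the topology, the ends, or the size of the metric in the rest of M, so there need not be any mass to work with. If (1.1) fails, Theorem 1 gives a scalar-flat counterexample. Thus (1.1) is necessary and sufficient. Theorem 3 applies to all maximal data satisfying the dominant energy condition, since these have R ≥ 0.

I do not prove an analogue of Theorem 3 in higher dimensions or for general convex sets. Some hypothesis is needed in general. For n ≥ 4 and 0 ≤ ζ ∈ C_c^∞(ℝ), the metric
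$$|dx'|^2+u^2dx_n^2,\qquad u=1+\zeta(x_n)(1+|x'|^2)^{-(n-3)/2},$$
is localized in a slab and has R = −2Δ_{x′}u/u ≥ 0. So finite energy cannot simply be deleted from Theorem 1(c) when n = 4 or 5.

Sections 2–4 prove Theorems 1 and 2. Sections 5–6 are independent of them and prove Theorem 3.

## 2. Convex sets and notation

Normalize so that B₄ ⊂ Ω, and write Ω_r = Ω ∩ B_r. Convexity gives Ω_{λr} ⊂ λΩ_r for λ ≥ 1. Thus V and w are nondecreasing, while V/rⁿ and w/r are nonincreasing. For j ≥ 0 put
$$r_j=2^j,\quad V_j=V(r_j),\quad w_j=w(r_j),\quad a_j=\frac{r_j^2}{V_j},\quad e_j=\frac{r_j^4}{V_jw_j^2}.$$
Then w_j ≥ 1, a_j ≤ e_j, and I(Ω) < ∞ if and only if Σe_j < ∞.

John's theorem gives points c_j and linear maps A_j with
$$c_j+A_jB_1\subset\Omega_{r_j}\subset c_j+nA_jB_1 .$$
Consequently
$$|\det A_j|\asymp V_j,\qquad \|A_j\|\le r_j,\qquad \|A_j^{-1}\|\le n/w_j,\qquad \Omega_{r_j}\subset 2nA_jB_1,\tag{2.1}$$
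and Ω_{r_j} lies in a slab of width 2nw_j.

The linearized scalar curvature at δ is
$$DR_\delta(h)=\partial_a\partial_bH^{ab},\qquad H=h-(\operatorname{tr}h)\delta .$$
The algebraic map h ↦ H is invertible.

## 3. Construction when I(Ω) < ∞

We pass the mass and dipole moment of the error to infinity along a chain of convex sets. Passing unit mass through the j-th set requires amplitude a_j and costs energy e_j.

### The chain

The set Ω is unbounded, so there is a unit vector ω with Ω + tω ⊂ Ω for all t ≥ 0. For j ≥ 0 put
$$U_j=\Omega_{r_j}+(2r_j,8r_j)\omega,\qquad T_j(y)=c_j+5r_j\omega+A_jy .$$
Then U_j ⊂ 9Ω_{r_j}, and r_j < x·ω < 9r_j on U_j.

Cover the annulus 1 ≤ |x| ≤ 2 by finitely many balls of radius 1/4 centred in it. List them, with repetitions, as U_{−N},…,U_{−1}, so that U_j meets U_{j+1} for each j < 0. For these indices let T_j be a similarity, with linear part A_j, taking B₁ into U_j ∩ U_{j+1}. Set r_j = V_j = w_j = a_j = e_j = 1 for j < 0.

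Call i and j *neighbours* if the closures of U_i and U_j meet. By (2.1), the following hold uniformly in j.

1. U_j is a convex subset of Ω∖B_{3/4}, and T_j(B₁) ⊂ U_j ∩ U_{j+1}.
2. The family is locally finite. Each j has boundedly many neighbours, and r, V, w are comparable for neighbours.
3. U_i ⊂ T_j(B_C) whenever i ≤ j or i is a neighbour of j.

Fix p > n and set ‖u‖_{j,s} = ‖u∘T_j‖_{W^{s,p}(ℝⁿ)}, applied to Cartesian components. By properties 1 and 3, A_j⁻¹A_i is bounded for neighbours, so their norms are uniformly equivalent.

Let 𝒳 consist of sequences of symmetric tensors (h_j), and 𝒴 of sequences of functions (f_j). In both cases the j-th entry is supported in the closure of U_j, and
$$\|h\|_{\mathcal X}=\sup_j a_j^{-1}\|h_j\|_{j,2},\qquad \|f\|_{\mathcal Y}=\sum_jV_j\|f_j\|_{j,0}.$$
Derivatives ∂^α in the original coordinates act entrywise.

### The linear equation

**Lemma 4.** *There is a bounded linear map S : 𝒴 → 𝒳 with DR_δ(Σ(Sf)_j) = Σf_j. Moreover*
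$$\|\partial^\alpha Sf\|_{\mathcal X}\le C\|\partial^\alpha f\|_{\mathcal Y}+C_\alpha\sum_{|\alpha'|<|\alpha|}\|\partial^{\alpha'}f\|_{\mathcal Y},\tag{3.1}$$
*where C is independent of α.*

*Proof.* Fix 0 ≤ η ∈ C_c^∞(B₁) with integral one. Bogovskiĭ's operator is
$$\mathcal B^a_\eta F(y)=\int F(z)(y-z)^a\int_1^\infty\eta(z+s(y-z))\,s^{n-1}\,ds\,dz .$$
By [CM, §3], it is pseudodifferential of order −1 and satisfies ∂_a𝓑^a_ηF = F − η∫F. Its output is supported in the convex hull of supp F ∪ supp η.

The commutator
$$\mathcal S_\eta^{ab}F=y^b\mathcal B_\eta^aF-\mathcal B_\eta^a(y^bF)$$
is the Bogovskiĭ-type operator of [MOT]. It is symmetric in a,b, has order −2, and has the same support property. In particular it is bounded from L^p to W^{2,p} on functions supported in a fixed ball. If F annihilates affine functions, then ∂_a𝒮^{ab}_ηF = 𝓑^b_ηF, and so ∂_a∂_b𝒮^{ab}_ηF = F.

Given f, let φ_j be the unique function such that φ_j∘T_j is η times an affine function and φ_j − Σ_{i≤j}f_i annihilates affine functions. We have Σ‖f_i‖_{L¹} ≲ ‖f‖_𝒴. Property 3 therefore gives, for every s,
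$$\|\varphi_j\|_{j,s}\le C_sV_j^{-1}\|f\|_{\mathcal Y}.\tag{3.2}$$

Put φ_{−N−1} = 0 and F_j = f_j + φ_{j−1} − φ_j. Then F_j is supported in the closure of U_j and annihilates affine functions, and ΣF_j = Σf_j. Define H_j by
$$H_j\circ T_j=A_j\,\mathcal S_\eta(F_j\circ T_j)\,A_j^{T}.$$
It is supported in the closure of U_j, solves ∂_a∂_bH_j^{ab} = F_j, and satisfies ‖H_j‖_{j,2} ≲ r_j²V_j⁻¹‖f‖_𝒴. Let (Sf)_j be the tensor h_j corresponding to H_j.

For (3.1), note that 𝒮_ηF is bilinear in (η,F) and commutes with simultaneous translations. Hence
$$\partial_v\mathcal S_\eta F=\mathcal S_\eta\partial_vF+\mathcal S_{\partial_v\eta}F$$
for constant vectors v. By linearity in η, the last operator also has order −2. In the coordinates y, the x-derivatives are constant vector fields of uniformly bounded length, since w_j ≥ 1. Iterating the formula and using (3.2) proves (3.1). ∎

### Proof of Theorem 2

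Rescale to g_λ(x) = g₀(λx). Let h⁰ = χ(g_λ−δ), where χ equals one on 1/2 ≤ |x| ≤ 1 and is supported in 1/4 ≤ |x| ≤ 2. Then h⁰ → 0 in C² as λ → ∞.

On |x| ≥ 1/2, the function R(δ+h⁰) is supported in 1 ≤ |x| ≤ 2. A fixed partition of unity writes it as Σ_{j<0}f_j⁰, with ‖f⁰‖_𝒴 → 0.

For h ∈ 𝒳, write $\bar h=\sum h_j$ and define
$$Q_j(h)=\int_0^1\big(DR_{\delta+\gamma}-DR_\delta\big)(h_j)\,d\tau,\qquad \gamma=h^0+\tau\bar h .$$
On |x| ≥ 1/2 we have
$$R(\delta+h^0+\bar h)=DR_\delta(\bar h)+\sum_j\big(f_j^0+Q_j(h)\big).$$
It therefore suffices to solve
$$h=-S(f^0+Q(h)).\tag{3.3}$$

The integrand of Q_j is a sum of terms
$$\gamma\,\partial^2h_j,\qquad \partial\gamma\,\partial h_j,\qquad \partial^2\gamma\,h_j,\qquad \partial\gamma\,\partial\gamma\,h_j,$$
with coefficients smooth in γ. Suppose ‖h⁰‖_{C²} + ‖h‖_𝒳 ≤ ε. Sobolev embedding and (2.1) give
$$\sup_{U_j}\big(|\gamma|+w_j|\partial\gamma|\big)+w_j^2\|1_{U_j}\partial^2\gamma\|_{j,0}\lesssim\varepsilon a_j .$$
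The a_j are bounded, so for small ε
$$V_j\|Q_j(h)\|_{j,0}\lesssim \varepsilon\|h\|_{\mathcal X}\,V_ja_j^2w_j^{-2}=\varepsilon\|h\|_{\mathcal X}\,e_j .$$
Since Σe_j < ∞, we obtain ‖Q(h)‖_𝒴 ≤ Cε‖h‖_𝒳. The same estimates give ‖DQ(h)‖ ≤ Cε. For small ε and large λ, (3.3) is a contraction on the ball of radius ε/2.

To prove smoothness, apply Leibniz' rule to ∂^αQ(h). The terms in which all derivatives fall on a single occurrence of h add up to DQ(h)∂^αh. The other terms are bounded in 𝒴, as above, in terms of h⁰ and the norms ‖∂^{α′}h‖_𝒳 with |α′| < |α|. By (3.1) and induction on |α|, the Picard iterates starting from zero satisfy
$$\|\partial^\alpha h^{(m+1)}\|_{\mathcal X}\le\tfrac12\|\partial^\alpha h^{(m)}\|_{\mathcal X}+C'_\alpha ,$$
with one choice of ε for all α. Thus the solution is smooth, and $|\partial^\alpha\bar h|\lesssim_\alpha a_j\to0$ on U_j. Also $\int|\partial\bar h|^2\lesssim\sum e_j$.

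Finally, $\bar h$ vanishes on B_{3/4} and outside Ω. Use $\delta+h^0+\bar h$ on |x| ≥ 1/2 and the rescaled metric g₀ elsewhere, then scale back. ∎

To obtain (a) ⇒ (b) in Theorem 1, apply Theorem 2 to a nonflat, scalar-flat, asymptotically flat metric on ℝⁿ and rescale. Such a metric is obtained by conformally deforming a small compactly supported perturbation of δ that is not conformally flat. The implication (b) ⇒ (c) follows by taking k = 0.

## 4. The obstruction when I(Ω) = ∞

Let (g,k) have finite energy. Put h = g−δ and H = h − (tr h)δ. Fix a cutoff 0 ≤ χ ≤ 1 that equals one on B₁ and is supported in B₂. Let χ_j(x) = χ(x/r_j), and set
$$m_j=\int H^{ab}\partial_a\partial_b\chi_j,\qquad E_j=\int_{r_j/2<|x|<4r_j}|\partial h|^2 .$$
The number m_j is an averaged ADM energy flux, and ΣE_j < ∞.

We need the following form of Witten's theorem. Compare [BC] for the positive energy theorem at this level of decay.

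**Lemma 5.** *Suppose that the dominant energy condition holds, that (g,k) = (δ,0) on a half-space P, and that liminf m_j ≤ 0. Then the data are trivial.*

*Proof.* Let ∇ be the spacetime spin connection determined by (g,k), and let D = Σe_a·∇_a, where (e_a) is an orthonormal frame. The operator D is formally self-adjoint. Witten's identity [Wi, PT] and the dominant energy condition give
$$|\nabla\psi|^2-|D\psi|^2\le\operatorname{div}Z(\psi),\qquad Z^a(\psi)=\operatorname{Re}\langle\psi,\nabla_a\psi+e_a\cdot D\psi\rangle .\tag{4.1}$$

Use the frame e_a = g^{−1/2}∂_a. Let Ψ₀ be the tuple formed by an orthonormal basis of constant spinors. Then ∇Ψ₀ ∈ L². Summing over the basis gives
$$Z^a(\Psi_0)=c\,\partial_bH^{ab}+O(|h||\partial h|),$$
with c > 0 depending only on n. The terms involving k cancel because the Clifford products e_b e₀ are traceless.

For large j, h vanishes on a fixed fraction of the annulus r_j < |x| < 2r_j. Poincaré's inequality then gives ∫|∂χ_j||h||∂h| ≲ E_j → 0. Multiply (4.1) by χ_j, integrate, and pass to a subsequence realizing liminf m_j. This yields
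$$\|\nabla(\Psi_0+\xi)\|_2\le\|D(\Psi_0+\xi)\|_2\qquad\text{for all }\xi\in C_c^\infty .\tag{4.2}$$

The space D(C_c^∞) is dense in L². Indeed, an L² spinor ζ orthogonal to it satisfies Dζ = 0. Then (4.1) gives ‖∇(χ_jζ)‖₂ ≤ ‖dχ_j·ζ‖₂ → 0. So ζ is parallel, hence constant on P, hence zero.

By (4.2) we may therefore choose ξ_l with ∇(Ψ₀+ξ_l) → 0 in L². The Sobolev inequality on P gives ξ_l → 0 in L^{2n/(n−2)}(P). On any ball B meeting the interior of P, Rellich's lemma gives
$$\|\psi\|_{H^1(B)}\le C_B\big(\|\nabla\psi\|_{L^2(B)}+\|\psi\|_{L^2(B\cap P)}\big).$$
Hence Ψ₀+ξ_l converges locally to a parallel tuple equal to Ψ₀ on P. This tuple is a frame, so ∇ is flat.

Flatness of ∇ says that (g,k) satisfies the Gauss and Codazzi equations of a hypersurface in Minkowski space. The fundamental theorem of hypersurfaces gives an immersion inducing (g,k). By completeness it is an entire graph. ∎

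*Proof of (c) ⇒ (a).* Suppose I(Ω) = ∞. Then w(r)/r → 0, since otherwise w ≳ r and V ≳ rⁿ, which would give I < ∞. In particular Ω ≠ ℝⁿ, so Ω misses a half-space.

The set Ω_{4r_j} lies in a slab of width at most 8nw_j, which is less than r_j/2 for large j. Integrating along segments normal to the slab gives
$$\int_{r_j<|x|<2r_j}|h|^2\lesssim w_j^2E_j .$$
By Cauchy–Schwarz,
$$m_j^2\lesssim r_j^{-4}V_jw_j^2E_j=E_j/e_j .$$
Since ΣE_j < ∞ and Σe_j = ∞, we have liminf|m_j| = 0. Lemma 5 shows that the data are trivial. This completes the proof of Theorem 1. ∎

## 5. An area estimate for discs

The following intrinsic estimate drives the proof of Theorem 3. Its square-root dependence on η produces the sharp threshold. From now on C denotes an absolute constant.

**Lemma 6.** *Let Σ be a compact Riemannian disc with Gauss curvature K, boundary geodesic curvature κ and boundary length ℓ. Let κ₀ be a smooth function on ∂Σ with 0 < κ₀ ≤ 1/r and ∫κ₀ = 2π. Suppose that*
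$$\int_\Sigma\big(|\nabla\phi|^2+K\phi^2\big)+\int_{\partial\Sigma}(\kappa-\kappa_0)\phi^2\ge-\eta\tag{5.1}$$
*for all Lipschitz φ with 1 ≤ φ² ≤ 2. If η is smaller than an absolute constant, then*
$$\sqrt{|\Sigma|/\pi}\ \ge\ r-C\ell\sqrt\eta .$$

*Proof.* By Gauss–Bonnet we can solve Δψ = K with ∂_νψ = κ₀−κ. Then (5.1) reads
$$\int_\Sigma\nabla\psi\cdot\nabla(\phi^2)-|\nabla\phi|^2\le\eta .$$
Taking φ² = 1 + min{(ψ−c)₊, 1} gives
$$\int_{\{c<\psi<c+1\}}|\nabla\psi|^2\le\tfrac43\eta\qquad\text{for every }c\in\mathbb R .\tag{5.2}$$

Put f = e^{−ψ}. The metric e^{2ψ}g_Σ is flat, and its boundary curvature is fκ₀ > 0. Under the developing map, the boundary becomes a closed curve of positive curvature and total turning 2π, hence a convex curve. So the flat disc is isometric to a convex planar domain D, and we take 0 ∈ D.

Work now in the Euclidean metric of D. Estimate (5.2) is conformally invariant, and
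$$\int_Df^2=|\Sigma|,\qquad\int_{\partial D}f=\ell .$$
Let X = ∫_D|∇f| and A(s) = |{f > s}|. The coarea formula and the planar isoperimetric inequality, applied to f·1_D, give
$$\int_0^\infty2\sqrt{\pi A(s)}\,ds\le X+\ell .$$
For m ∈ ℤ, Cauchy–Schwarz and (5.2) give
$$\int_{\{e^m<f\le e^{m+1}\}}|\nabla f|\le Ce^m\sqrt{\eta A(e^m)}\le C\sqrt\eta\int_{e^{m-1}}^{e^m}\sqrt{A(s)}\,ds .$$
Summing yields X ≤ C√η (X+ℓ). For small η, therefore, X ≤ Cℓ√η.

Let Π be the perimeter of D. We have |x| ≤ Π on D, x·ν ≥ 0 on ∂D, and |D| ≤ Π²/4π. Minkowski's formula and the divergence theorem give
$$r\Pi=r\int_{\partial D}f\kappa_0\,x\cdot\nu\le\int_{\partial D}f\,x\cdot\nu=\int_D(2f+x\cdot\nabla f)\le\Pi\Big(\sqrt{|\Sigma|/\pi}+X\Big).$$
This proves the lemma. ∎

## 6. Proof of Theorem 3

It suffices to show that M is flat. Indeed, M contains a Euclidean half-space, and a complete flat three-manifold with cubic volume growth is ℝ³.

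Suppose M is not flat. We first produce a cross-section with less than Euclidean area. We then minimize a capillary functional whose contact angle is determined by an ODE, and contradict Lemma 6.

Capillary surfaces are used for scalar curvature comparison of compact domains in [Gr, Li, CW, KY]. The confining potential in Step 4 is Gromov's μ-bubble device [Gr].

Throughout, ε > 0 is a sufficiently small absolute constant.

### Step 1. An area deficit

The unit balls about points of {dist(·,Ω_a) ≥ 1} are Euclidean metric balls of M. Hence this set is properly embedded in M. A compactly supported change of g therefore affects only a bounded part of it.

We may arrange, by such a change, that R ≥ 0 and R > 0 somewhere. To see this, suppose R ≡ 0. Take a connected smooth precompact domain O containing both a flat open set and a nonflat point. We use two known results.

- If ∇²N = N Ric and ΔN = 0 have a nonzero solution on O, then g is real-analytic on O, including across {N = 0} [Ch, §4].
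- If they have no nonzero solution, then for f ∈ C_c^∞(O) and small s there is a smooth metric, equal to g outside O, with scalar curvature sf [Co, Theorems 1 and 4].

The first alternative is excluded by the choice of O. The second gives the desired change.

Translate the vertical coordinate, now called t, so that Ω_a and the modified part of the exterior lie in {t ≥ 2}. Choose an embedded closed ball {|y| ≤ 1} in M whose interior meets the plane {t = 0} and at whose centre R > 0. Let
$$u_0=\exp\big(-\lambda/(1-|y|^2)\big)$$
in the ball, and u₀ = 0 outside. Fix a small closed neighbourhood of the centre on which R > 0. For large λ we have Δu₀ ≥ 0 outside that neighbourhood. For small s > 0, the metric (1−su₀)⁴g has scalar curvature
$$(1-su_0)^{-5}\big(R(1-su_0)+8s\Delta u_0\big)\ge0 .$$
Replace g by this metric. Every sufficiently large centred disc in {t = 0} now has area equal to its Euclidean area minus a fixed δ₀ > 0.

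The function a is nondecreasing, and (1.1) forces a(t)/t → 0. Adding a constant to a preserves (1.1). We may thus assume that {|x′| ≥ a(|t|)} is properly embedded in M and carries the Euclidean metric, where a(0) means a(0+).

### Step 2. An almost cylindrical wall

Let ā(r) = 4∫a(sr)ζ₀(s)ds, where ζ₀ is a smooth probability density supported in (1,2). Then ā is smooth and concave, and
$$4a\le\bar a\le8a,\qquad r|\bar a'|+r^2|\bar a''|\le C\bar a .$$
For large L, the even function ρ(t) = ā(√(L²+t²)) satisfies
$$\rho\ge4a(|t|),\qquad \rho'^2+|\rho\rho''|\le\varepsilon^2,\qquad\int_1^\infty t^2\rho^{-4}dt=\infty .\tag{6.1}$$
Also ρ(t) ≤ ρ(2t) ≤ 2ρ(t), and ρ is nondecreasing for t ≥ 0.

Let M′ = M∖{|x′| > ρ(t)}. Its boundary is S = {|x′| = ρ(t)}, and the collar {ρ/2 ≤ |x′| ≤ ρ} is Euclidean.

Let E₀ be the part of the half-space {t < 0} lying in M′. Its relative boundary is a disc of area πρ(0)² − δ₀.

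### Step 3. A barrier

**Lemma 7.** *There is a smooth function v on ℝ with 0 < v ≤ πρ², v(0) < δ₀, and v = πρ² for large |t|, such that*
$$|v''|+(v'/\rho)^2\le C\eta,\qquad\text{where }\ \eta:=\varepsilon^2v^2/\rho^4 .\tag{6.2}$$

*Proof.* Solve
$$u''=\varepsilon^2u^2/\rho^4,\qquad u'(0)=0,\qquad 0<u(0)<\min\{\delta_0,\rho(0)^2\}.$$
The solution is even, and u′ > 0 for t > 0. We claim that u/ρ² reaches the value 5 at a first time T > 0.

Otherwise u exists for all time, and we apply the Keller–Osserman argument. On [t,2t], multiplying the equation by u′ and integrating gives
$$u'^2\ge C^{-1}\varepsilon^2\rho(t)^{-4}\big(u^3-u(t)^3\big).$$
A second integration gives t ≤ Cε⁻¹ρ(t)²u(t)^{−1/2}. Equivalently, t²u″/u ≤ C.

The function y = tu′/u therefore satisfies ty′ ≤ y − y² + C with y(0) = 0, so it is bounded. Hence
$$(-1/u')'=u''/u'^2\ge C^{-1}\varepsilon^2t^2\rho^{-4}.$$
The left side is integrable on [1,∞), contradicting (6.1). This proves the claim.

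On [0,T], the function z = ρu′/u satisfies ρz′ ≤ εz + 5ε² − z² and z(0) = 0. Thus z ≤ 3ε.

Fix a smooth nondecreasing Θ with Θ(s) = s for s ≤ 1 and Θ(s) = π for s ≥ 4. Set v = ρ²Θ(u/ρ²) on [−T,T], and v = πρ² elsewhere. Where u ≤ ρ², estimate (6.2) follows from the equation and z ≤ 3ε. Everywhere else, v ≥ ρ², |v′| ≤ Cερ and |v″| ≤ Cε², so (6.2) holds there too. ∎

Note that η ≤ π²ε² and η₀ := inf η > 0. Let ϑ be the azimuthal angle on S, and define
$$W=\pi\rho^2-v,\qquad \omega=\frac{W}{2\pi}\,d\vartheta,$$
$$p=\rho',\qquad\gamma=(1+p^2)^{-1/2},\qquad b=\frac{v'}{2\pi\rho},\qquad\beta=\gamma(p-b).$$
Then W ≥ 0 and β have compact support, |W′| ≤ Cερ, and |β| ≤ Cε. The area form of S is dA = ργ⁻¹dt∧dϑ, so dω = β dA.

### Step 4. A compact minimizer

Choose a compactly supported function 0 ≤ ζ(t) ≤ 1 with |ζ′| ≤ 1/ρ. We require ζ = 1 within distance 7 of supp W in the metric |dt|/ρ. This is possible because ρ grows at most linearly.

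Fix a smooth function χ that vanishes near [0,1/2] and has χ(1) = 1. The vector field
$$Y=\zeta(t)\,\chi(|x'|/\rho)\,(x',0)$$
has compact support in the Euclidean collar, and |∇Y| ≤ C.

Let A₀ = ∫_S|β|. Let d ≥ 0 be a smooth proper function on M with |∇d| ≤ 1. The solution of y′ = y²/2 + η₀/A₀ with y(0) = 0 blows up in finite time. Hence there is L₁ such that, for every Λ > 0, some smooth function h ≥ 0 of d has the following properties:

- h = 0 near supp Y, supp β and the disc bounding E₀;
- h = Λ on {d ≥ L₁};
- |∇h| ≤ h²/2 + η₀/A₀.

Among sets E ⊂ M′ of locally finite perimeter, minimize
$$\mathcal F(E)=\operatorname{Per}(E;\operatorname{int}M')-\int_S\beta\,1_E+\int_{E\triangle E_0}h .$$
Here 1_E on S denotes the trace. Since β has compact support and |β| < 1, the functional is bounded below and lower semicontinuous in L¹_loc. So a minimizer E exists, and
$$\mathcal F(E)\le\mathcal F(E_0)=\pi\rho(0)^2-\delta_0-W(0)=v(0)-\delta_0<0 .\tag{6.3}$$
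In particular, the perimeter and potential terms are each at most A₀.

For large Λ, the set G = E△E₀ is bounded. Indeed, near the compact set {d = L₁+1} we have β = 0, and G is locally E or its complement. Removing a ball from G does not increase the potential term. This comparison and the relative isoperimetric inequality give the usual density bound
$$|G\cap B_s(x)|\ge cs^3\qquad(s\le s_0)$$
at points x of the essential closure of G with d(x) = L₁+1. The constants c and s₀ depend on the geometry but not on Λ.

On the other hand, |G ∩ {d ≥ L₁}| ≤ A₀/Λ. For large Λ, therefore, G misses a neighbourhood of {d = L₁+1}. Any part of G beyond this set could be discarded, lowering 𝓕. So G is bounded. Fix such a Λ.

In a three-manifold, minimizers of a capillary functional with smooth potential and smooth coefficient |β| < 1 are smooth up to the boundary. This is due to Taylor and De Philippis–Maggi; see [CEL, Theorem 1.1]. Thus the interface of E is a smooth compact two-sided surface. It has mean curvature ±h and meets S at the angle θ given by cos θ = β.

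Orient its boundary as the boundary of the wetted region E ∩ S. By Stokes' theorem and (6.3), some connected component Σ of the interface satisfies
$$|\Sigma|<\int_{\partial\Sigma}\omega .\tag{6.4}$$
In particular ∂Σ is nonempty.

Let ν be the outward conormal of Σ. Since Σ is minimal on supp Y, we have ∫_Σ div_ΣY = ∫_{∂Σ}Y·ν. Since p and β are small, Y·ν ≥ ζρ/2. Therefore
$$\int_{\partial\Sigma}\zeta\rho\,d\ell\le C|\Sigma| .\tag{6.5}$$

### Step 5. Stability

Let N be the unit normal of Σ pointing out of E. Let $\bar\nu$ be the outward conormal of the wetted region in S. Minimality gives the second variation inequality
$$\int_\Sigma|\nabla\phi|^2-\big(\operatorname{Ric}(N,N)+|\mathrm{II}_\Sigma|^2-|\nabla h|\big)\phi^2\ \ge\int_{\partial\Sigma}\Big(\frac{\mathrm{II}_S(\bar\nu,\bar\nu)}{\sin\theta}+\cot\theta\,\mathrm{II}_\Sigma(\nu,\nu)+\frac{\partial_{\bar\nu}\beta}{\sin^2\theta}\Big)\phi^2 .$$
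We use the identities
$$\operatorname{Ric}(N,N)+|\mathrm{II}_\Sigma|^2=\tfrac12\big(R+|\mathrm{II}_\Sigma|^2+h^2\big)-K,$$
$$\frac{\mathrm{II}_S(\bar\nu,\bar\nu)}{\sin\theta}+\cot\theta\,\mathrm{II}_\Sigma(\nu,\nu)=\frac{H_S}{\sin\theta}+H_\Sigma\cot\theta-\kappa .$$
Here H_Σ cot θ = 0 because hβ = 0. Using R ≥ 0, the bound on |∇h|, and |Σ| ≤ A₀, we obtain
$$\int_\Sigma\big(|\nabla\phi|^2+K\phi^2\big)+\int_{\partial\Sigma}(\kappa-q)\phi^2\ge-\eta_0\sup\phi^2,\qquad q=\frac{H_S}{\sin\theta}+\frac{\partial_{\bar\nu}\beta}{\sin^2\theta}.\tag{6.6}$$

Put σ = ρ dϑ/dℓ ∈ [−1,1] along ∂Σ. Then $\partial_{\bar\nu}t=\sigma\gamma$. With Z = 1 + 2pb − b², direct computation gives
$$H_S=\frac\gamma\rho-\gamma^3p',\qquad\sin^2\theta=\gamma^2Z,\qquad\beta'=\gamma^3p'(1+pb)-\gamma b',\qquad\rho b'=\frac{v''}{2\pi}-pb .$$
Consequently
$$\rho q=\frac{1-\gamma^2\rho p'}{\sqrt Z}+\sigma\,\frac{\gamma^2\rho p'(1+pb)+pb-v''/2\pi}{Z}.$$
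The coefficient of σ is O(ε²). At σ = 1 the expression equals
$$\frac{\sqrt Z+pb}{Z}+\gamma^2\rho p'\,\frac{1+pb-\sqrt Z}{Z}-\frac{v''}{2\pi Z}.$$
Since √Z = 1 + pb + O(b²), the terms linear in b cancel, and this equals 1 + O(b² + |v″|). By (6.2),
$$\rho q\ \ge\ 1-C\varepsilon^2(1-\sigma)-C\eta .\tag{6.7}$$

### Step 6. The surface is an almost horizontal disc

Taking φ = 1 in (6.6) gives
$$\int_{\partial\Sigma}q\le2\pi\chi(\Sigma)+\eta_0 .\tag{6.8}$$
The Euler characteristic χ(Σ) is at most 1. So (6.7) implies ∫_{∂Σ}dℓ/ρ ≤ 7. By (6.1), ρ varies by at most a factor 2 on each boundary circle Γ.

If Γ misses supp W, then ∫_Γω = 0. Otherwise ζ = 1 on Γ. Let n_Γ be its winding number about the axis, and let t_Γ be the height of any of its points. From |W′| ≤ Cερ and ∫_Γ|dϑ| ≤ 7 we get
$$\int_\Gamma\omega\le n_\Gamma W(t_\Gamma)+C\varepsilon\int_\Gamma\zeta\rho\,d\ell .$$
If all winding numbers were nonpositive, (6.5) would give ∫_{∂Σ}ω ≤ Cε|Σ|, contradicting (6.4).

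Thus some Γ has n_Γ ≥ 1. Since 2πn_Γ ≤ ∫_Γdℓ/ρ ≤ 7, we have n_Γ = 1. Now (6.7) and (6.8) force χ(Σ) > 0. So Σ is a disc and ∂Σ = Γ.

Choose a point of Γ where η is largest, and denote values there by a star. Set
$$\Delta=\int_\Gamma(1-\sigma)\frac{d\ell}\rho=\int_\Gamma\frac{d\ell}\rho-2\pi\ \ge0 .$$
By (6.7) and (6.8), Δ ≤ Cη_*. Since |dt/dℓ| ≤ √(1−σ²), Cauchy–Schwarz shows that t oscillates by at most Cρ_*√η_* along Γ. Hence
$$\min_\Gamma\rho\ge\rho_*(1-C\sqrt{\eta_*}),\qquad\int_\Gamma\omega\le\pi\rho_*^2-v_*+C\rho_*^2\sqrt{\eta_*}.\tag{6.9}$$

### Step 7. The contradiction

Define
$$\kappa_0=\frac{2\pi}{(2\pi+\Delta)\,\rho}\quad\text{on }\Gamma .$$
Then ∫κ₀ = 2π and κ₀ ≤ 1/ρ. By (6.7) and the bound on Δ,
$$\int_\Gamma(\kappa_0-q)_+\le C\eta_* .$$
So (6.6) implies hypothesis (5.1), with Cη_* in place of η. This number is at most Cε², hence small.

Apply Lemma 6 with r = min_Γρ and ℓ ≤ 14ρ_*. It gives
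$$|\Sigma|\ge\pi\rho_*^2-C\rho_*^2\sqrt{\eta_*}.$$
Combining this with (6.4) and (6.9), and recalling the definition of η, we find
$$v_*<C\rho_*^2\sqrt{\eta_*}=C\varepsilon\,v_* .$$
Since v_* > 0 and C is absolute, this is impossible for small ε. Therefore the original metric was flat, and Theorem 3 is proved. ∎
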